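\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ep}{\epsilon}
\newcommand{\bg}{\boldsymbol{\gamma}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\meas}{meas}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title[Sums of three squares and toral eigenfunctions]{Sums of three squares and large values of eigenfunctions on the three-dimensional torus}
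\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bourgain conjectured that a Laplace eigenfunction $\phi$ of frequency $R$ on $\R^3/\Z^3$ satisfies
\[
\|\phi\|_p\ll R^{\frac12-\frac3p+\ep}\|\phi\|_2\qquad(p\geq6).
\]
We prove this bound with $3$ replaced by $3-31p^{-1/4}$, so the conjectured exponent is correct to first order as $p\to\infty$. Earlier methods do not pass $5/2$. The proof amplifies exponential sums over the lattice points on a sphere by means of rational rotations, which are supplied by the recent zero-free half-plane for Dirichlet $L$-functions. We also obtain asymptotically sharp exponents for lattice point correlations and for discrete spherical averages on $\Z^3$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

The trigonometric polynomials
\begin{equation}\label{eq:phi}
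\phi(\theta)=\sum_{x\in\cE_n}c(x)\,e(x\cdot\theta),\qquad \cE_n:=\{x\in\Z^3:|x|^2=n\},\qquad e(t):=e^{2\pi it},
\end{equation}
are the eigenfunctions of the Laplacian on $\T^3=\R^3/\Z^3$ with eigenvalue $4\pi^2n$. Their size is governed by the additive structure of the representations of $n$ as a sum of three squares. Write $R=\sqrt n$ and $r=|\cE_n|$, and call $n$ \emph{admissible} if $n\not\equiv0,4,7\pmod 8$. For admissible $n$, the theorems of Gauss and Siegel give
\begin{equation}\label{eq:siegel}
R^{1-\ep}\ll r\ll R^{1+\ep}
\end{equation}
(see, for example, \cite{BRS}). Since $\cE_{4n}=2\cE_n$, and $\cE_n$ is empty when $n\equiv7\pmod 8$, the other values of $n$ bring nothing new.

In 1993 Bourgain \cite{Bo} made a conjecture for the $L^p$ norms of eigenfunctions on the torus of dimension $d$. It is often called the discrete restriction conjecture for the sphere. When $d=3$ it states that
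\begin{equation}\label{eq:conj}
\|\phi\|_p\ll_{p} R^{\frac12-\frac3p+\ep}\|\phi\|_2\qquad\text{for }p\geq6.
\end{equation}
The choice $c(x)=1$, for which $|\phi|\gg r$ on a ball of radius $\gg1/R$, shows that the constant $3$ cannot be increased.

For $d\geq4$, Bourgain proved his conjecture when $p\geq 2(d+1)/(d-3)$, and Bourgain and Demeter \cite{BD} extended the range to $p\geq2(d-1)/(d-3)$. These proofs use the circle method to bound the exponential sum over the sphere by $R^{(d-1)/2+\ep}$ away from rational points of small denominator. For $d=3$ such a bound is trivial, and \eqref{eq:conj} is not known for any finite $p$. The classical estimate $\|\phi\|_4\ll R^\ep\|\phi\|_2$ gives only
\[
\|\phi\|_p\ll R^{\frac12-\frac2p+\ep}\|\phi\|_2\qquad\text{for }p\geq4.
\]

Further progress has come from the study of the correlations
\[
C_s(n):=\#\big\{(x_1,\dots,x_{2s})\in\cE_n^{2s}:x_1+\dots+x_s=x_{s+1}+\dots+x_{2s}\big\}.
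\]
Here one expects $C_s(n)\ll_s R^{2s-3+\ep}$ for $s\geq3$. Benatar and Maffucci \cite{BM} proved that $C_3(n)\ll R^{11/3+\ep}$. Using incidence geometry, Mudgal \cite{Mu} obtained bounds of the form
\begin{equation}\label{eq:mudgal}
C_s(n)\ll_s R^{2s-\frac52+\lambda_s+\ep},\qquad\text{where $\lambda_s\to0$ as $s\to\infty$}.
\end{equation}
This corresponds to \eqref{eq:conj} with $3$ replaced by a quantity which tends to $5/2$. We know of no estimate for general $n$ which passes $5/2$.

Our main result shows that the correct limiting constant is $3$.

\begin{theorem}\label{thm:main}
Let $p\geq6$. For every $n\geq1$ and every $\phi$ as in \eqref{eq:phi} we have
\[
\|\phi\|_p\ll_p R^{\frac12-\frac3p+31p^{-5/4}}\|\phi\|_2.
\]
\end{theorem}

\begin{remark}
We do not prove \eqref{eq:conj} itself for any finite $p$. We have not optimized the constants, and Theorem~\ref{thm:main} passes $5/2$ only when $p>62^4$.
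\end{remark}

\begin{remark}
All of our theorems rely on the zero-free half-plane $\re s>7/8$ for Dirichlet $L$-functions, which is proved in the recent preprint \cite{OAI}. It enters the argument only through Lemma~\ref{lem:primes}. Any fixed half-plane $\re s>1-c$ with $c>0$, for real characters alone, would serve equally well.
\end{remark}

Theorem~\ref{thm:main} follows from a mean value estimate. By a \emph{weight} we mean a function $a:\cE_n\to\C$ with $|a|\leq1$. To each weight we attach the sum
\[
\sigma_a(\theta):=\frac1r\sum_{x\in\cE_n}a(x)\,e(x\cdot\theta).
\]

\begin{theorem}\label{thm:moments}
Let $k\geq1$ be real. For every admissible $n$ and every weight $a$ we have
\[
\int_{\T^3}|\sigma_a(\theta)|^k\,d\theta\ll_k R^{-3+23k^{-1/4}}.
\]
\end{theorem}

Taking $a=1$ and $k=2s$ improves \eqref{eq:mudgal} for large $s$.

\begin{corollary}\label{cor:energy}
For $s\geq1$ and admissible $n$ we have
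\[
r^{2s}R^{-3}\ll_s C_s(n)\ll_s r^{2s}R^{-3+20s^{-1/4}}.
\]
\end{corollary}

A second application concerns the spherical averages
\[
\mathcal A_nf(y):=\frac1r\sum_{x\in\cE_n}f(y-x),\qquad f:\Z^3\to\C.
\]
Hughes \cite{Hu} and Kesler and Lacey \cite{KL} proved $\ell^p$-improving inequalities for the analogous operators in higher dimensions (see also \cite{HY}). In dimension three we obtain an exponent which is sharp to first order as $p\to2$.

\begin{corollary}\label{cor:improving}
Let $1<p<2$, and define $p'$ and $k$ by $\frac1p+\frac1{p'}=1$ and $\frac1k=\frac1p-\frac1{p'}$. For admissible $n$ we have
\[
R^{-\frac3k}\ll\|\mathcal A_n\|_{\ell^p(\Z^3)\to\ell^{p'}(\Z^3)}\ll_p R^{-\frac3k+23k^{-5/4}}.
\]
\end{corollary}

Near a rational point of small denominator, $\sigma_1(\theta)$ can be studied through the coefficients of modular forms of half-integral weight, as in Duke's theorem \cite{Du}. We know of no power saving at a general point $\theta$. We therefore estimate the size of the set where $\sigma_a$ is large, without attempting to locate it.

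\begin{theorem}\label{thm:large}
Let $\delta>0$. For every admissible $n$ and every weight $a$ we have
\[
\meas\big\{\theta\in\T^3:|\sigma_a(\theta)|\geq R^{-\delta}\big\}\ll_\delta R^{-3+20\delta^{1/5}}.
\]
\end{theorem}

The proof of Theorem~\ref{thm:large} combines two estimates. The first, in Section~\ref{sec:line}, shows that few large values lie on any line with a short rational direction. It follows from Parseval's identity and the divisor bound.

The second uses the rational rotations which move points of $\cE_n$ to other points of $\cE_n$. These go back to Venkov, and they underlie Linnik's ergodic method \cite{Li, EMV}. Averaging along such symmetries before applying the Cauchy--Schwarz inequality is a familiar form of amplification (see \cite{Ve}). Our observation is that the difference of two distinct rotations has rank two, so that amplification moves a set of large values into a plane. In Section~\ref{sec:amp} we use a fourth moment to do this for two distinct planes at once, and we find that sums of points from the two planes are again large values. The planes meet in a line, so by the first estimate these sums are nearly all distinct. The number of large values is thereby almost squared, while the threshold is raised to a fixed power. We iterate this in Section~\ref{sec:square}. Growth arguments of this general shape are used by Bourgain, Glibichuk and Konyagin \cite{BGK} for exponential sums over subgroups of $\F_p^\times$, but we need no sum-product theorem. The remaining results are deduced in Section~\ref{sec:app}.

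\begin{notation}
We write $|x|$ for the Euclidean norm and $x\times y$ for the cross product. An estimate involving $\ep$ is asserted for every $\ep>0$, with an implied constant which may depend on $\ep$. Other dependencies are shown by subscripts. No constant depends on $n$ or on the weight. In Sections~\ref{sec:background}--\ref{sec:square} the integer $n$ is admissible, and we write $\cE=\cE_n$.
\end{notation}

\section{Background}\label{sec:background}

\subsection{Lattice points on circles}
The following lemma is well known (see \cite{BR}). We include its short proof.

\begin{lemma}\label{lem:plane}
For nonzero $u\in\Z^3$ and $s\in\Z$ we have
\[
\#\{x\in\cE:u\cdot x=s\}\ll(n|u|)^\ep.
\]
\end{lemma}

\begin{proof}
Choose a nonzero $w\in\Z^3$ orthogonal to $u$ with $|w|\leq|u|$. Given $s$, the point $x$ is determined by the integers $\alpha=w\cdot x$ and $\beta=(u\times w)\cdot x$. Expanding $x$ in the orthogonal basis $u,w,u\times w$ gives
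\[
\beta^2+|u|^2\alpha^2=m,\qquad\text{where}\quad m=|w|^2(n|u|^2-s^2)\leq n|u|^4.
\]
If $m\leq0$ there is at most one solution. If $m>0$, then $\beta+\alpha\sqrt{-|u|^2}$ is an integer of norm $m$ in an imaginary quadratic field. There are at most $6\tau(m)$ of these, where $\tau$ is the divisor function.
\end{proof}

\subsection{Split primes}
Let $\cP(L)$ be the set of odd primes $\ell\leq L$ with $\left(\frac{-n}{\ell}\right)=1$. We use the following result.

\begin{theorem}[\cite{OAI}]\label{thm:qrh}
No Dirichlet $L$-function has a zero in the half-plane $\re s>7/8$.
\end{theorem}

\begin{lemma}\label{lem:primes}
Fix $c>0$. If $n$ is sufficiently large in terms of $c$, and $L\geq n^c$, then
\[
|\cP(L)|\geq\frac{L}{3\log L}.
\]
\end{lemma}

\begin{proof}
The Kronecker symbol $\chi=\left(\frac{-4n}{\cdot}\right)$ is a nonprincipal character modulo $4n$. Theorem~\ref{thm:qrh} and the explicit formula \cite[Chapter 19]{Da} give
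\[
\sum_{\ell\leq L}\chi(\ell)\log\ell\ll L^{7/8}(\log nL)^2,
\]
where $\ell$ runs over primes. The primes dividing $4n$ contribute $O(\log 4n)$ to $\sum_{\ell\leq L}\log\ell$. The prime number theorem therefore gives $\sum_{\ell\in\cP(L)}\log\ell=(\frac12+o(1))L$.
\end{proof}

\subsection{Quaternions and rotations}\label{sec:quat}
Let $\cO$ be the ring of Hurwitz quaternions \cite[Chapter 11]{Vo}. It has $24$ units, and each of its left ideals is principal. We identify $\Z^3$ with the set of elements of $\cO$ of trace zero. For $\omega\in\cO$ and $x\in\Z^3$ we have $2\im\omega\in\Z^3$ and
\begin{equation}\label{eq:comm}
\omega x-x\omega=(2\im\omega)\times x.
\end{equation}

For an odd prime $\ell$, let $\cQ_\ell$ be the set of $\gamma\in\cO$ of norm $\ell$. Each $\gamma\in\cQ_\ell$ defines a rotation
\[
A_\gamma x:=\gamma x\gamma^{-1}=\frac{\gamma x\bar\gamma}{\ell}.
\]
The matrix $\ell A_\gamma$ is integral, and $A_\gamma^{-1}=A_\gamma^{T}=A_{\bar\gamma}$.

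Fix an isomorphism $\cO/\ell\cO\cong M_2(\F_\ell)$. It takes the norm to the determinant and the conjugate to the adjugate. Each $\gamma\in\cQ_\ell$ becomes a matrix of rank one, whose kernel is a line $\kappa(\gamma)\subset\F_\ell^2$.

\begin{lemma}\label{lem:rot}
Let $\ell$ be an odd prime.
\begin{enumerate}
\item[(i)] We have $|\cQ_\ell|=24(\ell+1)$.
\item[(ii)] If $\left(\frac{-n}\ell\right)=1$ and $x\in\cE$, then $A_\gamma x\in\cE$ for exactly $48$ elements $\gamma\in\cQ_\ell$.
\item[(iii)] If $\gamma\in\cQ_\ell$, and $x$, $y$, $A_\gamma x$, $A_\gamma y$ all lie in $\Z^3$, then $\ell$ divides $|x\times y|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a line $\kappa\subset\F_\ell^2$, the elements of $\cO$ which annihilate $\kappa$ form a left ideal of index $\ell^2$. Its $24$ generators are exactly the $\gamma\in\cQ_\ell$ with $\kappa(\gamma)=\kappa$. There are $\ell+1$ lines, and this gives (i).

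The image of $\bar\gamma$ modulo $\ell$ is $\kappa(\gamma)$. So for $x\in\Z^3$ we have
\begin{equation}\label{eq:eigenline}
A_\gamma x\in\Z^3\iff\gamma x\bar\gamma\equiv0\pmod\ell\iff x\,\kappa(\gamma)\subseteq\kappa(\gamma).
\end{equation}
If $x\in\cE$, then its characteristic polynomial is $t^2+n$. Under the hypothesis of (ii) this has two distinct roots in $\F_\ell$. Thus $x$ preserves exactly two lines, and (ii) follows.

In the situation of (iii), both $x$ and $y$ preserve $\kappa(\gamma)$ by \eqref{eq:eigenline}. Hence $xy-yx=2\,x\times y$ annihilates this line, and its norm is divisible by $\ell$.
\end{proof}

\subsection{The large spectrum}
It is convenient to sample $\sigma_a$ on a grid on which the rotations act. For each $n$, fix a prime $P$ with $2R\leq P\leq4R$. For a weight $a$ and $\xi\in\F_P^3$, set
\[
\widehat a(\xi):=\frac1r\sum_{x\in\cE}a(x)\,e\Big(\frac{x\cdot\xi}P\Big).
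\]
For $\lambda\geq1$, define
\[
\Spec(a,\lambda):=\big\{\xi\in\F_P^3:|\widehat a(\xi)|\geq1/\lambda\big\},\qquad N(\lambda):=\max_a|\Spec(a,\lambda)|,
\]
where the maximum is taken over all weights. Clearly $1\leq N(\lambda)\leq P^3$.

For each $\theta_0\in[0,1/P)^3$, the function $\xi\mapsto\sigma_a(\theta_0+\xi/P)$ is the transform of the weight $a(x)e(x\cdot\theta_0)$. Integrating over $\theta_0$, we find that
\begin{equation}\label{eq:sample}
\meas\big\{\theta\in\T^3:|\sigma_a(\theta)|\geq1/\lambda\big\}\leq P^{-3}N(\lambda).
\end{equation}

If $\gamma\in\cQ_\ell$ with $\ell<P$, then $A_\gamma$ can be reduced modulo $P$. Whenever $x$ and $A_\gamma x$ are both integral we have
\begin{equation}\label{eq:transpose}
e\Big(\frac{A_\gamma x\cdot\xi}P\Big)=e\Big(\frac{x\cdot A_\gamma^T\xi}P\Big),
\end{equation}
where $A_\gamma^T\xi$ is computed in $\F_P^3$.

\section{An estimate for large values on a line}\label{sec:line}

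On a line with a short direction, Parseval's identity already gives a bound which is polynomial in the threshold.

\begin{proposition}\label{prop:line}
Let $v\in\Z^3$ with $0<|v|\leq R$, and let $\xi_0\in\F_P^3$. For every weight $a$ and every $\lambda\geq1$ we have
\[
\big|\Spec(a,\lambda)\cap(\xi_0+\F_Pv)\big|\ll\lambda^2|v|\,n^\ep.
\]
\end{proposition}

\begin{proof}
By orthogonality,
\[
\sum_{t\in\F_P}|\widehat a(\xi_0+tv)|^2\leq\frac P{r^2}\,\#\big\{(x,y)\in\cE^2:v\cdot x\equiv v\cdot y\pmod P\big\}.
\]
Fix $x$. Since $|v\cdot y|\leq|v|R$ and $P\geq2R$, the congruence leaves at most $|v|+1$ possibilities for the integer $v\cdot y$. By Lemma~\ref{lem:plane}, each of these arises from $O(n^\ep)$ points $y$. Using \eqref{eq:siegel}, we see that the sum over $t$ is
\[
\ll\frac{P|v|n^\ep}r\ll|v|\,n^{2\ep}.
\]
Each point of $\Spec(a,\lambda)$ on the line contributes at least $\lambda^{-2}$ to this sum.
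\end{proof}

\section{Amplification by rational rotations}\label{sec:amp}

In this section and in the proof of Proposition~\ref{prop:square} we fix $0<\delta\leq1/20$ and set
\begin{equation}\label{eq:params}
\lambda=R^\delta,\qquad L=\lambda^5,\qquad J=|\cP(L)|.
\end{equation}
We assume that $n$ is sufficiently large in terms of $\delta$. Then $4L^2\leq4R^{1/2}\leq R<P$, and Lemma~\ref{lem:primes} gives
\begin{equation}\label{eq:J}
J\gg\frac{\lambda^5}{\log n}.
\end{equation}
Define
\[
\cQ:=\bigcup_{\ell\in\cP(L)}\cQ_\ell,\qquad\cQ(x):=\{\gamma\in\cQ:A_\gamma x\in\cE\}\quad(x\in\cE).
\]
By Lemma~\ref{lem:rot}, the set $\cQ(x)$ contains exactly $48$ elements of each norm $\ell\in\cP(L)$, and
\begin{equation}\label{eq:Qsize}
|\cQ(x)|=48J,\qquad|\cQ|\leq48JL.
\end{equation}

\subsection{Quadruples of rotations}
Given $\bg=(\gamma_1,\gamma_2,\gamma_3,\gamma_4)\in\cQ^4$, write $\ell_i$ for the norm of $\gamma_i$, and put $A_i=A_{\gamma_i}$. Set
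\[
u:=2\im(\bar\gamma_2\gamma_1),\qquad u':=2\im(\bar\gamma_4\gamma_3).
\]
These are integer vectors of length at most $2L$. The rotation $A_2^{-1}A_1$ is conjugation by $\bar\gamma_2\gamma_1$, and similarly for $A_4^{-1}A_3$, so
\begin{equation}\label{eq:axis}
A_1u=A_2u,\qquad A_3u'=A_4u'.
\end{equation}
We call $\bg$ \emph{degenerate} if $u\times u'=0$. Finally, we attach to $\bg$ the two matrices
\[
M:=(A_1-A_2)^T,\qquad M':=(A_3-A_4)^T,
\]
which we regard as linear maps on $\F_P^3$.

\begin{lemma}\label{lem:rank}
Suppose that $\bg$ is not degenerate.
\begin{enumerate}
\item[(i)] The vectors $u$ and $u'$ are linearly independent modulo $P$.
\item[(ii)] For all $\xi\in\F_P^3$ we have $u\cdot M\xi=0$ and $u'\cdot M'\xi=0$.
\item[(iii)] The kernels of $M$ and $M'$ are lines, each spanned by an integer vector of length at most $2L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $0<|u\times u'|\leq4L^2<P$. Part (ii) follows from \eqref{eq:axis}.

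The quaternion $\bar\gamma_2\gamma_1$ is invertible modulo $P$. A vector $x\in\F_P^3$ satisfies $A_1x=A_2x$ if and only if it commutes with this quaternion. By \eqref{eq:comm} the condition is $u\times x=0$, which means that $x\in\F_Pu$. So $M$ has rank two. Since $M=A_1^{-1}-A_2^{-1}$, it follows from \eqref{eq:axis} that the kernel of $M$ contains $\ell_1A_1u$. This is a nonzero integer vector of length at most $2L^2<P$, and therefore it spans the kernel. The same argument applies to $M'$.
\end{proof}

The next lemma shows that degenerate quadruples are rare.

\begin{lemma}\label{lem:degenerate}
We have
\[
\frac1{r(48J)^4}\sum_{x\in\cE}\#\big\{\bg\in\cQ(x)^4:\bg\text{ is degenerate}\big\}\leq\frac1{2\lambda^4}.
\]
\end{lemma}

\begin{proof}
At most $O(L^3)$ points of $\cE$ are parallel to a nonzero integer vector of length at most $2L$. These points contribute $O(L^3/r)$ to the left side.

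Let $x$ be any other point of $\cE$. The proportion of $\bg\in\cQ(x)^4$ with $\ell_1=\ell_2$ or $\ell_3=\ell_4$ is at most $2/J$. Suppose that $\bg\in\cQ(x)^4$ is degenerate, with $\ell_1\neq\ell_2$ and $\ell_3\neq\ell_4$. The quaternions $\bar\gamma_2\gamma_1$ and $\bar\gamma_4\gamma_3$ are not real, because their norms are not squares. Thus $u$ and $u'$ are nonzero and parallel, and \eqref{eq:axis} gives
\[
A_3u=A_4u\in\ell_3^{-1}\Z^3\cap\ell_4^{-1}\Z^3=\Z^3.
\]
Since $A_4x$ is also integral, Lemma~\ref{lem:rot}(iii) shows that $\ell_4$ divides $|u\times x|^2$. This integer depends only on $x$, $\gamma_1$ and $\gamma_2$. It is nonzero by our choice of $x$, and it is at most $4L^2n\leq n^2$. So for given $x$, $\gamma_1$ and $\gamma_2$ there are only $O(\log n)$ possibilities for $\ell_4$.

Using \eqref{eq:siegel}, \eqref{eq:J} and the inequality $\lambda^{20}\leq R$, we conclude that the left side is
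\[
\ll\frac{L^3}r+\frac{\log n}J\ll\frac{n^\ep}{\lambda^5}.
\]
The lemma follows on taking $\ep$ small in terms of $\delta$.
\end{proof}

\subsection{The fourth moment}
We can now produce a new set of large values from a given one.

\begin{proposition}\label{prop:amp}
Let $a$ be a weight, and suppose that $\Omega=\Spec(a,\lambda)$ is not empty. Then there are a nondegenerate quadruple $\bg\in\cQ^4$ and a weight $b$ such that
\[
\#\big\{(\xi,\xi')\in\Omega^2:M\xi+M'\xi'\in\Spec(b,\lambda^{25})\big\}\geq\lambda^{-25}|\Omega|^2.
\]
\end{proposition}

\begin{proof}
For a function $g$ on $\cE$, define
\[
(Tg)(x):=\frac1{48J}\sum_{\gamma\in\cQ(x)}g(A_\gamma x).
\]
The map $(x,\gamma)\mapsto(A_\gamma x,\bar\gamma)$ is an involution of the set of pairs with $x\in\cE$ and $\gamma\in\cQ(x)$. Together with \eqref{eq:Qsize}, this shows that
\[
\sum_{x\in\cE}(Tg)(x)=\sum_{x\in\cE}g(x).
\]
Take $g=g_\xi$, where $g_\xi(x):=a(x)e(x\cdot\xi/P)$. For $\xi\in\Omega$, the Cauchy--Schwarz inequality gives
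\[
\lambda^{-2}\leq|\widehat a(\xi)|^2\leq\frac1r\sum_{x\in\cE}|Tg_\xi(x)|^2.
\]
We average this over $\xi\in\Omega$ and apply the Cauchy--Schwarz inequality in $x$ once more. The result is
\begin{equation}\label{eq:fourth}
\lambda^{-4}\leq\frac1r\sum_{x\in\cE}\Big(\frac1{|\Omega|}\sum_{\xi\in\Omega}|Tg_\xi(x)|^2\Big)^2.
\end{equation}

For $\bg\in\cQ^4$, define a weight $a_{\bg}$ by
\[
a_{\bg}(x):=
\begin{cases}
a(A_1x)\,\overline{a(A_2x)}\,a(A_3x)\,\overline{a(A_4x)}&\text{if }\bg\in\cQ(x)^4,\\
0&\text{otherwise}.
\end{cases}
\]
This weight does not depend on $\xi$. Expanding and using \eqref{eq:transpose}, we find that the right side of \eqref{eq:fourth} equals
\[
\frac1{r(48J)^4}\sum_{x\in\cE}\ \sum_{\bg\in\cQ(x)^4}a_{\bg}(x)\,\frac1{|\Omega|^2}\sum_{\xi,\xi'\in\Omega}e\Big(\frac{x\cdot(M\xi+M'\xi')}P\Big).
\]
By Lemma~\ref{lem:degenerate}, the degenerate quadruples contribute at most $1/(2\lambda^4)$ in absolute value. For the others we take the sum over $x$ inside, and obtain
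\[
\frac1{2\lambda^4}\leq\frac1{(48J)^4}\sum_{\substack{\bg\in\cQ^4\\ \text{nondegenerate}}}\frac1{|\Omega|^2}\sum_{\xi,\xi'\in\Omega}\big|\widehat{a_{\bg}}(M\xi+M'\xi')\big|.
\]
By \eqref{eq:Qsize} there are at most $(48JL)^4$ quadruples. So for some nondegenerate $\bg$, the weight $b=a_{\bg}$ satisfies
\[
\frac1{|\Omega|^2}\sum_{\xi,\xi'\in\Omega}\big|\widehat b(M\xi+M'\xi')\big|\geq\frac1{2\lambda^4L^4}=\frac1{2\lambda^{24}}.
\]
Since $|\widehat b|\leq1$, the proportion of pairs for which the summand is at least $\lambda^{-25}$ is at least $\frac12\lambda^{-24}-\lambda^{-25}$. This is at least $\lambda^{-25}$ when $\lambda\geq4$.
\end{proof}

\section{A second estimate for the large spectrum}\label{sec:square}

Theorem~\ref{thm:large} will be obtained by iterating an inequality between two values of $N$.

\begin{proposition}\label{prop:square}
Let $0<\delta\leq1/20$. If $n$ is admissible and sufficiently large in terms of $\delta$, then
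\[
N(R^\delta)^2\leq R^{135\delta}N(R^{25\delta}).
\]
\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{thm:large} from Proposition~\ref{prop:square}]
For $\delta>0$, set
\[
G(\delta):=\limsup_{\substack{n\to\infty\\ n\text{ admissible}}}\frac{\log N(R^\delta)}{\log R}.
\]
By \eqref{eq:sample}, it is enough to show that $G(\delta)<20\delta^{1/5}$. We always have $G(\delta)\leq3$, which settles the case $\delta>1/20$.

Put $H(\delta)=G(\delta)+6\delta$. For $\delta\leq1/20$, the proposition gives
\[
2H(\delta)\leq G(25\delta)+147\delta\leq H(25\delta).
\]
Let $j$ be the least integer for which $25^j\delta>1/20$. Then $25^j\delta\leq5/4$, so $H(25^j\delta)\leq21/2$. Also $2^{-j}\leq25^{-j/5}<(20\delta)^{1/5}$. Applying the last display $j$ times, we obtain
\[
G(\delta)\leq H(\delta)\leq2^{-j}H(25^j\delta)\leq\tfrac{21}2(20\delta)^{1/5}<20\delta^{1/5}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
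Let $\lambda$ and $L$ be as in \eqref{eq:params}. Choose a weight $a$ for which $\Omega=\Spec(a,\lambda)$ has $N(\lambda)$ elements. Let $\bg$ and $b$ be given by Proposition~\ref{prop:amp}, and put
\[
\Omega^*:=\Spec(b,\lambda^{25}),\qquad\Gamma:=\big\{(\xi,\xi')\in\Omega^2:M\xi+M'\xi'\in\Omega^*\big\}.
\]
Then $|\Gamma|\geq\lambda^{-25}|\Omega|^2$. By the Cauchy--Schwarz inequality, there are at least $|\Gamma|^2/|\Omega|$ triples $(\xi,\xi',\xi_0')$ for which $(\xi,\xi')$ and $(\xi,\xi_0')$ both belong to $\Gamma$. We may therefore fix $\xi_0'\in\Omega$ so that the set
\[
\Gamma_0:=\big\{(\xi,\xi')\in\Gamma:(\xi,\xi_0')\in\Gamma\big\}
\]
satisfies
\begin{equation}\label{eq:gamma0}
|\Gamma_0|\geq\lambda^{-50}|\Omega|^2.
\end{equation}

Fix $\zeta\in\Omega^*$. We count the pairs $(\xi,\xi')\in\Gamma_0$ with
\begin{equation}\label{eq:fiber}
M\xi+M'\xi'=\zeta.
\end{equation}
For such a pair, the point $z:=M\xi+M'\xi_0'$ belongs to $\Omega^*$. Lemma~\ref{lem:rank}(ii) and \eqref{eq:fiber} give
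\[
u\cdot z=u\cdot M'\xi_0',\qquad u'\cdot z=u'\cdot M\xi=u'\cdot\zeta.
\]
The right sides do not depend on the pair. By Lemma~\ref{lem:rank}(i), these equations confine $z$ to a fixed line with direction $u\times u'$. Since $|u\times u'|\leq4L^2\leq R$, Proposition~\ref{prop:line} shows that the number of possibilities for $z$ is
\[
\ll\lambda^{50}L^2n^\ep=\lambda^{60}n^\ep.
\]

The point $z$ determines $M\xi$, and then \eqref{eq:fiber} determines $M'\xi'$. By Lemma~\ref{lem:rank}(iii), each of $\xi$ and $\xi'$ is now confined to a line whose direction is an integer vector of length at most $2L^2$. Both points belong to $\Spec(a,\lambda)$. So by Proposition~\ref{prop:line} there are
\[
\ll\lambda^2L^2n^\ep=\lambda^{12}n^\ep
\]
possibilities for each.

Thus \eqref{eq:fiber} has $O(\lambda^{84}n^{3\ep})$ solutions in $\Gamma_0$. Summing over $\zeta\in\Omega^*$ and using \eqref{eq:gamma0}, we find that
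\[
N(\lambda)^2\ll\lambda^{134}n^{3\ep}|\Omega^*|\leq\lambda^{134}n^{3\ep}N(\lambda^{25}).
\]
The proposition follows on taking $\ep$ small in terms of $\delta$.
\end{proof}

\section{Application to eigenfunctions and spherical averages}\label{sec:app}

We first pass from large values to moments.

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Let $\ep>0$, and set $\delta_j=j\ep/k$ for $0\leq j\leq j_0:=\lceil3/\ep\rceil$. The set where $|\sigma_a|<R^{-\delta_{j_0}}$ contributes at most $R^{-3}$ to the integral. For $1\leq j\leq j_0$, Theorem~\ref{thm:large} shows that the set where $R^{-\delta_j}\leq|\sigma_a|\leq R^{-\delta_{j-1}}$ contributes
\[
\ll_k R^{-3+20\delta_j^{1/5}-k\delta_j+\ep}.
\]
These sets cover $\T^3$, since $|\sigma_a|\leq1$. The function $20\delta^{1/5}-k\delta$ is largest at $\delta=(4/k)^{5/4}$, where it takes the value $16\sqrt2\,k^{-1/4}$. Since $16\sqrt2<23$, the theorem follows on taking $\ep$ small in terms of $k$.
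\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $4\mid n$, then $\phi(\theta)=\phi_0(2\theta)$ for an eigenfunction $\phi_0$ attached to $n/4$, and $\phi$ and $\phi_0$ have the same norms. Since the exponent in the theorem is positive, we may assume that $n$ is admissible.

Let $k=\lfloor p/2\rfloor$, so that $k\geq p/3$. For $v\in\Z^3$, let $\rho(v)$ be the number of ways to write $v=x_1+\dots+x_k$ with $x_i\in\cE_n$. Theorem~\ref{thm:moments} gives
\[
\rho(v)=r^k\int_{\T^3}\sigma_1(\theta)^k\,e(-v\cdot\theta)\,d\theta\ll_k r^kR^{-3+23k^{-1/4}}.
\]
By Parseval's identity and the Cauchy--Schwarz inequality,
\[
\|\phi\|_{2k}^{2k}=\sum_v\Big|\sum_{x_1+\dots+x_k=v}c(x_1)\cdots c(x_k)\Big|^2\leq\max_v\rho(v)\,\|\phi\|_2^{2k}.
\]
We also have $\|\phi\|_\infty\leq r^{1/2}\|\phi\|_2$. Therefore
\[
\|\phi\|_p^p\leq\|\phi\|_\infty^{p-2k}\|\phi\|_{2k}^{2k}\ll_p r^{p/2}R^{-3+23k^{-1/4}}\|\phi\|_2^p.
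\]
The theorem follows from \eqref{eq:siegel}, because $23k^{-1/4}\leq23\cdot3^{1/4}p^{-1/4}<31p^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:energy} and~\ref{cor:improving}]
We have
\[
C_s(n)=r^{2s}\int_{\T^3}|\sigma_1(\theta)|^{2s}\,d\theta.
\]
The upper bound in Corollary~\ref{cor:energy} follows from Theorem~\ref{thm:moments}, since $23\cdot2^{-1/4}<20$. The lower bound holds because $|\sigma_1(\theta)|\geq1/2$ when $|\theta|\leq1/(6R)$.

For Corollary~\ref{cor:improving}, write $F(\theta)=\sum_yf(y)e(y\cdot\theta)$. The Fourier series with coefficients $\mathcal A_nf$ is $\sigma_1F$. The inequalities of Hausdorff--Young and H\"older give
\[
\|\mathcal A_nf\|_{\ell^{p'}}\leq\|\sigma_1F\|_{L^p}\leq\|\sigma_1\|_{L^k}\|F\|_{L^{p'}}\leq\|\sigma_1\|_{L^k}\|f\|_{\ell^p}.
\]
The upper bound now follows from Theorem~\ref{thm:moments}. For the lower bound, take $f$ to be the indicator function of the ball $|y|\leq2R$, and note that $\mathcal A_nf(y)=1$ when $|y|\leq R$.
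\end{proof}

\begin{thebibliography}{EMV}

\bibitem[BM]{BM} J. Benatar and R. W. Maffucci, \emph{Random waves on $\T^3$: nodal area variance and lattice point correlations}, Int. Math. Res. Not. (2019), no. 10, 3032--3075.

\bibitem[Bo]{Bo} J. Bourgain, \emph{Eigenfunction bounds for the Laplacian on the $n$-torus}, Internat. Math. Res. Notices (1993), no. 3, 61--66.

\bibitem[BD]{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. (2) \textbf{182} (2015), 351--389.

\bibitem[BGK]{BGK} J. Bourgain, A. A. Glibichuk and S. V. Konyagin, \emph{Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. (2) \textbf{73} (2006), 380--398.

\bibitem[BR]{BR} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces and nodal sets}, Geom. Funct. Anal. \textbf{22} (2012), 878--937.

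\bibitem[BRS]{BRS} J. Bourgain, Z. Rudnick and P. Sarnak, \emph{Spatial statistics for lattice points on the sphere I: Individual results}, arXiv:1606.05880.

\bibitem[Da]{Da} H. Davenport, \emph{Multiplicative number theory}, third ed., Graduate Texts in Mathematics 74, Springer, 2000.

\bibitem[Du]{Du} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988), 73--90.

\bibitem[EMV]{EMV} J. S. Ellenberg, P. Michel and A. Venkatesh, \emph{Linnik's ergodic method and the distribution of integer points on spheres}, arXiv:1001.0897.

\bibitem[HY]{HY} R. Han and F. Yang, \emph{Sharp $\ell^p$-improving estimates for fixed-radius discrete spherical averages}, arXiv:2608.08893.

\bibitem[Hu]{Hu} K. Hughes, \emph{$\ell^p$-improving for discrete spherical averages}, Ann. H. Lebesgue \textbf{3} (2020), 959--980.

\bibitem[KL]{KL} R. Kesler and M. T. Lacey, \emph{$\ell^p$-improving inequalities for discrete spherical averages}, Anal. Math. \textbf{46} (2020), 85--95.

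\bibitem[Li]{Li} Yu. V. Linnik, \emph{Ergodic properties of algebraic fields}, Springer, 1968.

\bibitem[Mu]{Mu} A. Mudgal, \emph{Additive energies on spheres}, J. London Math. Soc. (2) \textbf{106} (2022), 2927--2958.

\bibitem[OAI]{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\re s>7/8$}, preprint, 30 September 2026, \texttt{github.com/openai/math}.

\bibitem[Ve]{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. (2) \textbf{172} (2010), 989--1094.

\bibitem[Vo]{Vo} J. Voight, \emph{Quaternion algebras}, Graduate Texts in Mathematics 288, Springer, 2021.

\end{thebibliography}

\end{document}
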